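\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{Definition}{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\G}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Ztr}{\Z_{\mathrm{tr}}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Nis}{\mathrm{Nis}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator*{\Rlim}{Rlim}
\DeclareMathOperator*{\colim}{colim}

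\title{Algebraic cycles with modulus, rigid analytic cycles\\ and $p$-adic motivic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}
\maketitle

\begin{abstract}
Let $X$ be smooth over a complete discrete valuation ring of mixed characteristic. We prove that the Binda--Saito cycle complexes of $X$ along the multiples of the special fiber compute relative motivic cohomology, as a pro-system, integrally and in all weights. We also define higher Chow groups of rigid analytic cycles, relate them to continuous $K$-theory, and show that cycles with modulus form the fiber of analytification. For a $p$-adic field and weights $i\ge2$, the completion of Bloch's cycle complex along the modulus computes Galois cohomology with coefficients in $\widehat\Z(i)$.
\end{abstract}

\tableofcontents

\section*{Introduction}

The cycle complex with modulus $z^i(X|D,\bullet)$ of Binda and Saito \cite{BS} grew out of the additive cycles of Bloch and Esnault \cite{BE}. Its purpose is to describe the relative $K$-groups $K_*(X,D)$ by algebraic cycles. Over a field there is much evidence that it does so, especially when $D$ is replaced by the system of all its multiples; see \cite{Ru,RS,GK} for the Milnor range and \cite{IK} for $K_0$. Kai's moving lemma \cite{Kai} provides the functoriality that such a theory needs.

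The definition of the complex, and the main geometric constructions of \cite{Kai}, also make sense over a discrete valuation ring of mixed characteristic. There the natural moduli are the multiples of the special fiber. The $K$-theory of these thickenings is the home of $p$-adic regulators and of the deformation theory of cycle classes \cite{BEK}. Its motivic filtration was constructed by Bouis \cite{Bo1}, following Elmanto and Morrow \cite{EM}, by means of topological cyclic homology. We show that cycles with modulus give the same answer, and that so do rigid analytic cycles.

Throughout, $\OO$ is a complete discrete valuation ring with uniformizer $\pi$, fraction field $F$ of characteristic $0$, and residue field $k$ of characteristic $p>0$. The field $k$ need not be perfect, and $p$ and the ramification are arbitrary.

\subsection*{Cycles with modulus}

Let $X$ be a smooth separated $\OO$-scheme of finite type and $X_m:=X\otimes\OO/\pi^m$. Write $\Z(i)$ for the motivic complex of \cite{Bo1}, and $\Z(i)(X,X_m)$ for the fiber of $\Z(i)(X)\to\Z(i)(X_m)$. Put
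\[
H^j(X|X_m,\Z(i)):=\mathbb H^{j-2i}(X_\Nis,z^i(-|\pi^m,\bullet)).
\]

\begin{Theorem}\label{Th:modulus}
For every $i\ge0$, the towers of complexes of sheaves on $X_\Nis$
\[
\{z^i(-|\pi^m,\bullet)\}_m\qquad\text{and}\qquad\{\Z(i)(-,(-)_m)[2i]\}_m
\]
are naturally pro-quasi-isomorphic. Consequently there is a convergent spectral sequence of pro-abelian groups
\[
E_2^{a,b}=\{H^{a-b}(X|X_m,\Z(-b))\}_m\ \Longrightarrow\ \{K_{-a-b}(X,X_m)\}_m .
\]
\end{Theorem}

\subsection*{Analytic higher Chow groups}

Roughly, a cycle has modulus $\pi^m$ when it avoids the polydisc of radius $|\pi|^{-m}$ in the cube. This suggests looking at the cycles that live on that polydisc.

\begin{Definition}
Let $A$ be a smooth affinoid $F$-algebra. Let $z^i_\an(A,\bullet;m)$ be the cubical complex of codimension $i$ cycles on $\Spec A\langle\pi^mt_1,\dots,\pi^mt_n\rangle$ which meet the faces properly. The \emph{analytic higher Chow groups} of $A$ are
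\[
\CH^i_\an(A,n):=H_n\bigl(\Rlim_m z^i_\an(A,\bullet;m)\bigr).
\]
\end{Definition}

Let $k^\an(A)$ be the connective analytic $K$-theory pro-spectrum of Kerz, Saito and Tamme \cite{KST}.

\begin{Theorem}\label{Th:affinoid}
The groups $\CH^i_\an(A,n)$ are contravariant for all morphisms of smooth affinoid spaces, and they form a bigraded ring. There is a strongly convergent spectral sequence
\[
E^2_{a,b}=\CH^b_\an(A,a+b)\ \Longrightarrow\ \pi_{a+b}\Rlim k^\an(A).
\]
\end{Theorem}

If $A$ has a regular model, the abutment is the continuous $K$-theory of $A$ in degrees $\ge0$, by \cite{KST}.

For $X$ as above, let $z^i_\an(-,\bullet;m)$ be the complex on $X_\Nis$ defined by $\Spec R\mapsto z^i_\an(\widehat R[1/\pi],\bullet;m)$, where $\widehat R$ is the $\pi$-adic completion. Put
\[
\Z(i)_\an(X):=\Rlim_m R\Gamma(X_\Nis,z^i_\an(-,\bullet;m))[-2i].
\]
Write $z^i(X_F,\bullet)$ for Bloch's cubical complex of the generic fiber.

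\begin{Theorem}\label{Th:gaga}
Analytification of cycles induces a pro-quasi-isomorphism
\[
\{z^i((-)_F,\bullet)/z^i(-|\pi^m,\bullet)\}_m\simeq\{z^i_\an(-,\bullet;m)\}_m
\]
on $X_\Nis$, and there is an exact triangle
\[
\Z(i-1)(X_k)[-2]\to\Rlim_m\Z(i)(X_m)\to\Z(i)_\an(X)\to .
\]
\end{Theorem}

\subsection*{Local fields}

For $X=\Spec\OO$ no sheafification is involved. Set
\[
\widehat z^{\,i}(F,\bullet):=\varprojlim_m z^i(F,\bullet)/z^i(\OO|\pi^m,\bullet).
\]
Its elements are infinite sums of algebraic cycles whose terms tend to infinity $p$-adically.

\begin{Corollary}\label{Cor:local}
We have $H_n(\widehat z^{\,i}(F,\bullet))\cong\CH^i_\an(F,n)$. If $F$ is a finite extension of $\Q_p$ and $i\ge2$, these groups are isomorphic to the continuous Galois cohomology groups $H^{2i-n}(F,\widehat\Z(i))$.
\end{Corollary}

So every such Galois cohomology class is represented by a convergent series of algebraic cycles, and all relations are given by convergent series too.

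\subsection*{Earlier work}

Simplices of growing radius are taken from \cite{KST}, where the $K$-theoretic analogue of the triangle in Theorem \ref{Th:gaga} is proved. Their integral models are the degenerating simplices of \cite{BE}. The unit polydisc underlies Ayoub's rigid motives \cite{Ay}. Park \cite{Pa} used rigid analytic cycles over $k(\!(t)\!)$ in the Milnor range. A set-theoretic modulus condition like that of \S\ref{Sec:translation} appears in \cite{Mi}. Lemma \ref{Lem:local} adapts Voevodsky's injectivity argument \cite[Lecture 11]{MVW}, and Lemma \ref{Lem:resolution} uses the henselian resolutions of \cite[Appendix A]{EHKSY}.

\subsubsection*{Organization of the paper}

Each polydisc has three versions: Zariski, henselian and complete. They are introduced in \S\ref{Sec:prelim}. In \S\ref{Sec:moving} we prove a moving lemma which identifies the cycle complex of any of them with its motivic cohomology; this gives Theorem \ref{Th:affinoid}. In \S\ref{Sec:translation} we extend cycles from the Zariski polydisc to the whole cube, using parallel translation with modulus. In \S\ref{Sec:Noether} we pass from the Zariski to the henselian polydisc, using Kai's normalization lemma. The remaining proofs are in \S\ref{Sec:main}, and \S\ref{Sec:remarks} records what is not proved.

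\section{Preliminaries}\label{Sec:prelim}

Fix $i\ge0$. Write $\square^n=\Spec\Z[t_1,\dots,t_n]$, with faces $t_j=0,1$, and $\Delta^n=\Spec\Z[t_0,\dots,t_n]/(\sum t_j-1)$. A cube or a simplex counts as a face of itself.

\subsection{Complexes and towers}

A simplicial or cubical complex is identified with its total complex. In the cubical case we divide out the degenerate part, which is an exact operation.

A map of towers of complexes, with cones $C_m$, is a \emph{pro-quasi-isomorphism} if for all $n,m$ there is an $m'\ge m$ such that $H_n(C_{m'})\to H_n(C_m)$ is zero. We use the same word for zigzags of such maps. When the towers depend on a ring $R$, \emph{we require $m'$ to be independent of $R$}. With this convention, pro-quasi-isomorphisms of complexes of sheaves can be checked on stalks. Since $X_\Nis$ has finite cohomological dimension, they induce pro-isomorphisms on hypercohomology and isomorphisms after $\Rlim$.

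For an abelian presheaf $\cF$, let $C_*\cF:=\cF(-\times\Delta^*)$.

\begin{lemma}\label{Lem:homotopy}
Let $Y^\bullet$ be a cubical (pro-)scheme over $\square^\bullet$ or a cosimplicial one over $\Delta^\bullet$. Then $\A^1$-homotopic maps of presheaves induce homotopic maps on $\cF(Y^\bullet)$, and $\cF(Y^\bullet)\to C_*\cF(Y^\bullet)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
The two evaluation maps $\cF(Y^\bullet\times\A^1)\to\cF(Y^\bullet)$ are homotopic. The homotopy is the pull-back by $Y^{n+1}\to Y^n\times\A^1$ in the cubical case, and the alternating sum over the prism maps in the simplicial case. This proves the first claim. It follows that each $\cF(Y^\bullet)\to\cF(Y^\bullet\times\Delta^q)$ is a homotopy equivalence, which proves the second.
\end{proof}

\subsection{Polydiscs}

Let $R$ be a flat noetherian $\OO$-algebra and $m\ge1$. Let $\Gamma$ be a product of cubes and simplices, with coordinates $t_j$. Define
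\[
R[\Gamma]_m:=R[\pi^mt_j]\subset R[\Gamma],\qquad I:=(\pi,\pi^mt_j)\subset R[\Gamma]_m .
\]
The ring $R[\Gamma]_m$ is a polynomial ring over $R$. It is functorial for affine linear maps of $\Gamma$ with integer coefficients. Reduction modulo $\pi^mR[\Gamma]$ gives an augmentation $R[\Gamma]_m\to R/\pi^m$.

Given an ideal $J$, one can invert $1+J$, henselize along $J$, or complete along $J$. We denote these operations by $?=z,h,c$. Let $P^?_m(\Gamma)$ be the result for the ideal $(\pi)\subset R[\Gamma]_m$, and $Q^?_m(\Gamma)$ the result for the ideal $I$. There are natural maps, compatible with the augmentations,
\begin{equation}\label{Eq:interleave}
P^?_{m+1}(\Gamma)\to Q^?_{m+1}(\Gamma)\to P^?_m(\Gamma).
\end{equation}
We put $\Gamma^?_m:=\Spec P^?_m(\Gamma)[1/\pi]$. This gives cubical schemes $\square^{\bullet,?}_m$ and cosimplicial schemes $\Delta^{\bullet,?}_m$.

The ring $R$ will be a smooth $\OO$-algebra, a henselian local ring of one, or (for $?=c$) a ring of definition of a smooth affinoid algebra. In all these cases $\Gamma^?_m$ is regular and noetherian.

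\subsection{Cycle complexes}

Call a cubical $\Q$-scheme $Y^\bullet$ over $\square^\bullet$ \emph{regular} if:
\begin{itemize}
\item each $Y^n$ is affine, regular, noetherian and finite-dimensional;
\item the degeneracy maps are flat;
\item the face maps identify $Y^{n-1}$ with the Cartier divisors $\{t_j=0\}$ and $\{t_j=1\}$ of $Y^n$.
\end{itemize}
Examples are $\square^{\bullet,?}_m$, and $U\times\square^\bullet$ for a smooth affine $F$-scheme $U$.

A closed subset of $Y^n$ is \emph{good} if it meets every face in codimension $\ge i$. Let $z^i(Y^\bullet)$ be the complex of codimension $i$ cycles with good support. Thus $z^i(U\times\square^\bullet)=z^i(U,\bullet)$, and $z^i(\square^{\bullet,c}_m)=z^i_\an(\widehat R[1/\pi],\bullet;m)$.

Let $R$ be smooth over $\OO$ and $U=\Spec R[1/\pi]$. In terms of valuations, the subcomplex $z^i(R|\pi^m,\bullet)\subset z^i(U,\bullet)$ of \cite{BS}, \cite[\S1.1]{Kai} is generated by the integral cycles $Z$ such that
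\[
\prod_j\max(1,|t_j|)\ge|\pi|^{-m}
\]
for every valuation $|\cdot|$ of the function field of $Z$ with $|R|\le1$. Define
\[
N_m(R):=\ker\bigl(z^i(U,\bullet)\to z^i(\square^{\bullet,z}_m)\bigr).
\]

\begin{lemma}\label{Lem:modulus}
We have $N_m(R)\subset z^i(R|\pi^m,\bullet)$, and these inclusions form a pro-quasi-isomorphism.
\end{lemma}

\begin{proof}
An integral $Z\subset U\times\square^n$ misses $\square^{n,z}_m$ if and only if its closure in $\Spec R[\square^n]_m$ misses $\{\pi=0\}$. This means that for every valuation as above with $|\pi|<1$, some $|t_j|$ exceeds $|\pi|^{-m}$. Hence in degree $n$ we have $z^i(R|\pi^{nm+1},n)\subset N_m(R)\subset z^i(R|\pi^m,n)$.
\end{proof}

\subsection{Motivic complexes}

We use the following known results.

\begin{enumerate}
\item[(M1)] $\Z(i)$ is a Nisnevich sheaf on quasi-compact quasi-separated schemes and commutes with filtered colimits of rings. The complexes $\Z(i)[2i]$ are the graded pieces of a natural multiplicative filtration on $K$-theory. On a noetherian scheme of dimension $d$ this filtration is complete and $H^j(-,\Z(i))=0$ for $j>i+d$. See \cite[Theorem C]{Bo1} and \cite{Bo2}.

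\item[(M2)] On ind-smooth schemes over a field or a Dedekind domain, $\Z(i)$ is classical motivic cohomology \cite[Theorem 6.1]{BK}. So it is $\A^1$-invariant there, and it lies in cohomological degrees $\le i$ on their local rings \cite[Corollary 4.4]{Ge}. For $X$ smooth over $\OO$, the fiber of $\Z(i)(X)\to\Z(i)(X_F)$ is $\Z(i-1)(X_k)[-2]$ \cite{Le2}.

\item[(M3)] Let $\Z(i)^{\mathrm{lisse}}$ be the left Kan extension of $\Z(i)$ from smooth $\Z$-algebras. For a local ring $B$ we have $\Z(i)^{\mathrm{lisse}}(B)\simeq\tau^{\le i}\Z(i)(B)$ \cite[Theorem D]{Bo2}.

\item[(M4)] Let $p$ be nilpotent in $B$ and let $J$ be a nilpotent ideal. By the definition in \cite{Bo1}, the fiber of $\Z(i)(B)\to\Z(i)(B/J)$ is relative syntomic cohomology. It is derived $p$-complete and lies in degrees $\le i$ \cite[Theorem 5.2]{AMMN}.
\end{enumerate}

Now let $Y$ be a regular noetherian quasi-affine $\Q$-scheme. By Popescu's theorem it is a limit of smooth quasi-affine ones. For a smooth quasi-projective $\Q$-scheme $T$, let $\Ztr(T)(Y)$ be the group of finite correspondences from $Y$ to $T$. It is the group completion of $\Hom(Y,\coprod_d\operatorname{Sym}^dT)$ \cite[Theorem 6.8]{SV}, so it commutes with such limits. Put
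\[
\cP:=\Ztr(\PP^i)/\Ztr(\PP^{i-1}),\qquad M:=C_*\cP .
\]
Here and below, quotients are taken in presheaves.

\begin{enumerate}
\item[(M5)] There is a natural quasi-isomorphism $M(Y)\simeq\Z(i)(Y)[2i]$. No sheafification is needed. For smooth $Y$ this is a theorem of Friedlander and Voevodsky \cite[Theorem 8.1]{FV}, and the general case follows by passing to the limit.

\item[(M6)] Let $W\subset Y$ be closed of codimension $\ge i$. Then the fiber of $M(Y)\to M(Y\setminus W)$ has homology only in degree $0$, where it is the group of codimension $i$ cycles supported on $W$. This identification commutes with pull-backs which preserve the bound on the codimension.
\end{enumerate}

The first part of (M6) follows by stratifying $W$ and using purity for regular schemes over a field \cite{CD}. For the second part, the groups are torsion-free, and the Chern class with supports $c_i$ is natural and equals $(-1)^{i-1}(i-1)!$ times the cycle class (for $i\geq 1$).

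\section{Moving lemma}\label{Sec:moving}

\begin{theorem}\label{Th:moving}
For every regular cubical scheme $Y^\bullet$, the cycle class map is a quasi-isomorphism $z^i(Y^\bullet)\simeq M(Y^\bullet)$. It is natural for flat maps.
\end{theorem}

\begin{proof}
Good subsets are stable under finite unions and under pull-back by faces and degeneracies. So their complements form a cubical pro-scheme $Y^\bullet_\circ$. By (M6), $z^i(Y^\bullet)$ is the fiber of $M(Y^\bullet)\to M(Y^\bullet_\circ)$. By Lemma \ref{Lem:homotopy}, it remains to show that $\cP(Y^\bullet_\circ)$ is acyclic.

For $a\in\A^i(\Q)$, consider the subpresheaf
\[
\cP_a:=\Ztr(\PP^i\setminus a)/\Ztr(\PP^{i-1})\subset\cP .
\]
Since $\PP^i\setminus a$ is a line bundle over $\PP^{i-1}$, the complex $\cP_a(Y^\bullet_\circ)$ is acyclic by Lemma \ref{Lem:homotopy}. So it suffices to show that every element of $\cP(Y^n_\circ)$ lies in $\cP_a(Y^n_\circ)$ for some $a$.

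Represent the element by a cycle $Z\subset(Y^n\setminus W)\times\PP^i$, finite over $Y^n\setminus W$, with $W$ good. Let $y_1,\dots,y_i$ be the coordinates of $\A^i$. For a face $G$ of $Y^n$, put $Z_G:=|Z|\cap(G\times\A^i)$. Choose $a_1,\dots,a_i\in\Q$ successively so that, for every $G$, the function $y_\nu-a_\nu$ vanishes on no irreducible component of
\[
Z_G\cap\{y_1=a_1,\dots,y_{\nu-1}=a_{\nu-1}\}.
\]
Each step excludes finitely many values. Every point of $Z_G\cap\{y=a\}$ is then the end of a chain of $i$ proper specializations in $Z_G$. As $Z$ is finite, its image has codimension $\ge i$ in $G$.

Hence the union $W'$ of $W$ and the image of $|Z|\cap\{y=a\}$ is closed and good. Over $Y^n\setminus W'$ the cycle $Z$ avoids $a$, as required.
\end{proof}

\begin{lemma}\label{Lem:cube-simplex}
For $?=z,h,c$, the maps
\[
\{M(\square^{\bullet,?}_m)\}_m\to\{M((\square^\bullet\times\Delta^\bullet)^?_m)\}_m\leftarrow\{M(\Delta^{\bullet,?}_m)\}_m
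\]
are pro-quasi-isomorphisms.
\end{lemma}

\begin{proof}
Fix $q$ and identify $\Delta^q$ with $\A^q$. The zero section splits the map
\[
M(\square^{\bullet,?}_m)\to M((\square^\bullet\times\A^q)^?_m).
\]
Scalar multiplication defines maps $(\Gamma\times\A^q\times\A^1)^?_m\to(\Gamma\times\A^q)^?_{2m}$. As in Lemma \ref{Lem:homotopy}, they show that the transition map from level $2m$ to level $m$ is homotopic to a map factoring through the zero section. So it kills the homology of the complementary summand. Only finitely many $q$ contribute in each total degree, which proves the claim for the first map. The second is treated in the same way, using prisms.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:affinoid}]
Let $R$ be a ring of definition of $A$. By Theorem \ref{Th:moving}, Lemma \ref{Lem:cube-simplex} and (M5),
\[
\Rlim_m z^i_\an(A,\bullet;m)\simeq\Rlim_m\Z(i)(\Delta^{\bullet,c}_m)[2i].
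\]
The right-hand side is functorial in $A$ and multiplicative.

By definition, $k^\an(A)$ is the tower of realizations of $K(\Delta^{\bullet,c}_m)$; these spectra are connective since the schemes are regular. Give them the filtration of (M1). On $\Delta^{n,c}_m$ its $i$-th step is $(i-\dim A-n)$-connective. So it is $(i-\dim A)$-connective after realization, and $(i-\dim A-1)$-connective after $\Rlim$. The associated spectral sequence is the required one.
\end{proof}

\section{Parallel translation with modulus}\label{Sec:translation}

In this section $R$ is smooth over $\OO$ and $m$ is fixed. Write $U=\Spec R[1/\pi]$, $V^n=U\times\square^n$ and $L^n=\square^{n,z}_m$. So $L^n$ is a filtered intersection of affine open subsets of $V^n$. The closure in $V^n$ of a good subset of $L^n$ need not be good. Nevertheless:

\begin{theorem}\label{Th:extension}
The restriction $z^i(V^\bullet)\to z^i(L^\bullet)$ has acyclic cokernel.
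\end{theorem}

Bloch's localization theorem does not apply directly, since $L^n$ is not the product of a subset of $U$ with $\square^n$. We will apply it in auxiliary simplicial directions, and use a small parameter $\epsilon$ to absorb these directions into the polydisc.

\subsection{Auxiliary complexes}

Put $\A_N=\Spec F[\epsilon^{1/N}]$ and $\G_N=\A_N\setminus0$, with the integers $N$ ordered by divisibility. For $Y=V^n$ or $L^n$, let $\cZ(Y)$ be the colimit over $N$ of Bloch's \emph{simplicial} complexes of codimension $i$ cycles on $Y\times\G_N$. We consider two kinds of subcomplexes.
\begin{itemize}
\item $\cZ_\square(Y)$ consists of the cycles which meet $G\times\G_N\times E$ properly, for all faces $G$ of $Y$ and $E$ of $\Delta^q$.
\item $\cZ^\circ(Y)$ consists of the \emph{negligible} cycles. These are the cycles whose restriction to $L^n$ has closure in $L^n\times\A_N\times\Delta^q$ disjoint from $\{\epsilon=0\}$.
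\end{itemize}
Put $\cZ^\circ_\square=\cZ^\circ\cap\cZ_\square$. A cycle is negligible if and only if, over $L^n$, it is supported on a hypersurface
\begin{equation}\label{Eq:negligible}
1+\epsilon^{1/N}g=0,\qquad g\in\OO(L^n\times\A_N\times\Delta^q).
\end{equation}

\begin{lemma}\label{Lem:faces}
For $Y=V^n$ and $Y=L^n$, the inclusions $\cZ_\square(Y)\subset\cZ(Y)$ and $\cZ^\circ_\square(Y)\subset\cZ^\circ(Y)$ are quasi-isomorphisms.
\end{lemma}

\begin{proof}
Consider $L^n$ first. We recall two moving lemmas for a smooth affine variety $Y'$ with finitely many given subvarieties.
\begin{itemize}
\item The cycles meeting these subvarieties properly on all faces form a quasi-isomorphic subcomplex of Bloch's complex \cite[Part I, II.3.5]{Le1}.
\item The same holds for the cycle complex of $Y'\times\A^1$ with modulus $Y'\times0$, and the products of the subvarieties with $\A^1$. This is Kai's moving lemma for additive cycles \cite[\S1.3]{Kai}; see \cite[\S6]{Kai} for the simplicial form.
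\end{itemize}
Let $Y'$ run through the affine open neighborhoods of $L^n$. The first statement, for $Y'\times\G_N$, settles $\cZ(L^n)$. If $g$ in \eqref{Eq:negligible} has degree $\le d$ in the coordinates of $\Delta^q$, the cycle has modulus $\epsilon^{1/Nd}$ on $\A_{Nd}$. Conversely, a cycle with modulus is negligible. So $\cZ^\circ(L^n)$ is the filtered colimit of the complexes of $Y'\times\A_N$ with modulus $Y'\times0$, and the second statement applies.

For $V^n$, take $v\in F^n$ and translate the cube coordinates:
\[
\Phi_v\colon V^n\times\A_N\times\A^1\to V^n\times\A_N,\qquad(y,\epsilon,s)\mapsto(y+s\epsilon v,\epsilon).
\]
This map is smooth. On $\{\epsilon=0\}$ it is the projection, so $\Phi_v^*$ preserves negligibility. Triangulating $\A^1\times\Delta^q$, we get a homotopy on $\cZ(V^n)$ and on $\cZ^\circ(V^n)$ from the identity to the translation by $\epsilon v$.

Let $Z$ be a cycle. Let $G$ be a face of $V^n$, and let $E$ be a face of the triangulation, lying over the face $E'$ of $\Delta^q$. As $v$ varies we get a smooth map
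\[
\A^n\times G\times\G_N\times(E\setminus\{s=0\})\to V^n\times\G_N\times E'.
\]
So for general $v$, the set $\Phi_v^{-1}|Z|$ meets $G\times\G_N\times E$ properly away from $s=0$. On $s=0$ it coincides with the preimage of $|Z|$ under the projection. Therefore the translate of $Z$ lies in $\cZ_\square$, and the homotopy of $Z$ lies in $\cZ_\square$ if $Z$ does. One $v$ works for finitely many cycles. Hence $\cZ/\cZ_\square$ and $\cZ^\circ/\cZ^\circ_\square$ are acyclic.
\end{proof}

\begin{lemma}\label{Lem:rows}
The following complex is acyclic:
\[
\mathcal E^n:=\cZ_\square(L^n)\big/\bigl(\operatorname{im}\cZ_\square(V^n)+\cZ^\circ_\square(L^n)\bigr).
\]
\end{lemma}

\begin{proof}
We use the localization technique of Bloch \cite{Bl}, in the following form contained in \cite[Theorem 1.9]{Le2}. Let $Y'\subset Y$ be an open subset of a variety over $F$. Let $Z$ be an element of degree $q$ of Bloch's simplicial complex of $Y'$, each of whose faces extends to an element of the complex of $Y$. Then there is an element $Z_1$ of the complex of $Y'$ such that $Z-\partial Z_1$ extends to $Y$. Moreover $Z_1$ is an integral combination of pull-backs of $Z$ by maps $\mathrm{id}\times\gamma$, where $\gamma\colon\Delta^{q+1}\to\Delta^q$.

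Such pull-backs preserve negligibility. Every homology class of a simplicial abelian group has a representative all of whose faces vanish. Hence both $\cZ(V^n)\to\cZ(L^n)$ and $\cZ^\circ(V^n)\to\cZ^\circ(L^n)$ have acyclic cokernel. They have the same kernel, so the injection
\[
\cZ(V^n)/\cZ^\circ(V^n)\to\cZ(L^n)/\cZ^\circ(L^n)
\]
is a quasi-isomorphism. By Lemma \ref{Lem:faces} the same is true with the subscript $\square$. The cokernel of that injection is $\mathcal E^n$.
\end{proof}

\subsection{Proof of Theorem \ref{Th:extension}}

Consider Serre's maps $\sigma\colon\square^q\to\Delta^q$,
\[
(u_1,\dots,u_q)\mapsto\bigl(1-u_1,\ u_1(1-u_2),\ \dots,\ u_1\cdots u_{q-1}(1-u_q),\ u_1\cdots u_q\bigr).
\]
On the faces $u_j=1$ and $u_q=0$ they restrict to the Serre maps of the $q+1$ facets of $\Delta^q$. On the faces $u_j=0$ with $j<q$ they are degenerate. Also, $\sigma$ maps each open face of $\square^q$ smoothly to a face of $\Delta^q$.

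So pull-back along
\[
L^{n+q}\to L^n\times\square^q\xrightarrow{\ \mathrm{id}\times\sigma\ }L^n\times\Delta^q
\]
defines a chain map $\sigma^*$ to $z^i(L^\bullet)$ from the total complex of the cycles on $L^n\times\Delta^q$ which meet all faces properly. It is the identity for $q=0$. The same holds, compatibly, for $V^\bullet$.

Let $Z\in z^i(L^n)$ represent a homology class of the cokernel. View it as a cycle of bidegree $(n,0)$ in the total complex of $\mathcal E^\bullet$, constant in $\epsilon$. By Lemma \ref{Lem:rows} we can write
\[
Z=\partial Z_1+Z_2+Z_3
\]
in the total complex of $\cZ_\square(L^\bullet)$, where $Z_2$ comes from $\cZ_\square(V^\bullet)$ and $Z_3$ is negligible. Choose $N$ such that all these cycles are defined over $\G_N$.

For all but finitely many $e\in F^\times$, the divisor $\epsilon^{1/N}=e$ meets their supports properly on every face. Restrict the equation to this divisor and apply $\sigma^*$. The cycle $Z$ is unchanged, $\partial Z_1$ becomes a boundary, and $Z_2$ becomes the restriction of an element of $z^i(V^\bullet)$.

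Each component of $Z_3$ satisfies an equation \eqref{Eq:negligible}. Here $\sigma^*g$ is a polynomial in $\epsilon^{1/N}$ with coefficients in $P^z_m(\square^n)[1/\pi]$. If $e$ has sufficiently large valuation, then
\[
1+e\,\sigma^*g(e)\in1+\pi P^z_m(\square^n)
\]
is a unit. So $Z_3$ becomes zero, and the class of $Z$ vanishes. \qed

\section{Noether's normalization and algebraization}\label{Sec:Noether}

In this section $R$ is the henselian local ring of a smooth $\OO$-scheme at a point of the special fiber. Then $Q^z_m(\Delta^n)$ and $Q^h_m(\Delta^n)$ are local rings.

\begin{theorem}\label{Th:algebraization}
The map $\{M(\Delta^{\bullet,z}_m)\}_m\to\{M(\Delta^{\bullet,h}_m)\}_m$ is a pro-quasi-isomorphism.
\end{theorem}

The case $i=0$ is trivial, so let $i\ge1$. We first replace $\cP$ by
\[
\cT:=\Ztr(\A^i)/\Ztr(\A^i\setminus0).
\]
Its advantage is that a cycle is zero in $\cT$ as soon as it avoids the origin. This lets us discard the unwanted branches of an algebraic function.

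\subsection{A local vanishing lemma}

\begin{lemma}\label{Lem:local}
Let $\cF$ be a homotopy invariant presheaf with transfers on smooth $F$-schemes which vanishes on fields. Then $\cF(Q[1/\pi])=0$ for $Q=Q^z_m(\Delta^n)$ and $Q=Q^h_m(\Delta^n)$.
\end{lemma}

\begin{proof}
We only use that $\OO$ is henselian. We may assume that $k$ is infinite. Indeed, if $k$ is finite, then for almost all primes $\ell$ the ring $R$ stays local over the unramified $\Z_\ell$-extension of $\OO$, and one concludes by transfers for two such primes.

Call a connected smooth affine $\OO$-scheme $Y$ of relative dimension $d$ \emph{well embedded} if it has a closed embedding in some $\A^r_\OO$ whose projective closure meets the hyperplane at infinity of $\PP^r_k$ in dimension $<d$. Kai's normalization lemma \cite[\S4]{Kai} says that every point of the special fiber of a smooth $\OO$-scheme has a well embedded Nisnevich neighborhood. If $Y$ is well embedded, so is $Y\times\A^n$. Hence in both cases $Q$ is a filtered colimit of local rings $B=\OO_{Y,y}$, with $Y$ well embedded and $y\in Y_k$.

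Take $\alpha\in\cF(B[1/\pi])$. There are proper closed subsets $T'\subset T\subset Y$, with $y\notin T'$, such that $\alpha$ is defined on $Y_F\setminus T'$ and vanishes on $Y_F\setminus T$. Replace both by the closures of their generic fibers. Then $\dim T_k<d$. If $d=0$ we are done.

Otherwise, lift a general linear projection over $k$. We get a finite flat map
\[
(\rho,w)\colon Y\to\A^{d-1}_\OO\times\A^1
\]
which is \'etale at $y$, with $\rho|_{T_k}$ finite. Let $C:=\Spec B\times_{\A^{d-1}}Y$, with projection $\varphi\colon C\to Y$. This curve is finite flat over $\Spec B[w]$, and smooth over $B$ along the diagonal section $S$. Let $S_0$ be the closed point of $S$. Let $\Sigma$ be the finite set of points of the closed fiber of $C$ which lie in $\varphi^{-1}(T)$ and differ from $S_0$.

The closed subscheme $2S\sqcup\Sigma$ is finite over $B$. Choose a finite $B$-submodule $J\subset\OO(C)$ which surjects onto its coordinate ring. For every $N$ there is then a $b\in J$ such that
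\[
f:=w^N+b
\]
generates the ideal of $S$ near $S$ and has no zero on $\Sigma$. Also choose $e\in\OO(C)$ which vanishes on $\varphi^{-1}(T')\cup\Sigma$ but not at $S_0$.

Let $u$ be a variable. The coefficients of the characteristic polynomial of $b+ue$ over $B[w,u]$ have degrees in $w$ bounded independently of $b\in J$. So for large $N$ the norm of $f+ue$ is monic in $w$, and
\[
H:=\{f+ue=0\}\subset C\times\A^1
\]
is finite and flat over $B[u]$.

We have $H_0=S\sqcup D$. The schemes $D$ and $H_1$ are finite over the local ring $B$, and they avoid $\varphi^{-1}(T)$ on the closed fiber. So they avoid it everywhere. In particular $f$ has no zero on $\varphi^{-1}(T')$. As $e$ vanishes there, $H$ avoids $\varphi^{-1}(T')$.

After inverting $\pi$, the scheme $H$ is thus a homotopy of finite correspondences into $Y_F\setminus T'$. It gives $\alpha=S^*\alpha=H_1^*\alpha-D^*\alpha=0$.
\end{proof}

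\subsection{Moving away the other branches}

\begin{proposition}\label{Prop:branches}
For every $m$, the map $\cT(\Delta^{\bullet,z}_m)\to\cT(\Delta^{\bullet,h}_m)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
The map is injective by faithful flatness, so we show that the quotient is acyclic. Write $P=P^z_m(\Delta^n)$ and $P^h=P^h_m(\Delta^n)$; both are regular domains. A homotopy class of the quotient is represented by $Z\in\Ztr(\A^i)(P^h[1/\pi])$ with faces
\[
d_jZ=W_j+E_j,
\]
where $W_j$ is defined over $\Delta^{n-1,z}_m$ and $E_j$ avoids the origin of $\A^i$. Put $a=(1,0,\dots,0)$ and
\[
\mu\colon\A^1\times\A^i\to\A^i,\qquad\mu(\eta,y)=\mu_\eta(y)=\eta y+(1-\eta)a .
\]
We will find $\eta\in P^h$ close to $1$ such that $\mu_\eta(Z)$ is zero in the quotient. Then we will connect $\eta$ to $1$.

\medskip
\emph{Step 1: choice of $\eta$.}
The cycle $Z$ is defined over $P'[1/\pi]$ for an \'etale $P$-algebra $P'\subset P^h$ with $P'/\pi=P/\pi$. Let $S$ be the normalization of $P$ in $\Frac P'$. It is finite over $P$, say of generic degree $\delta+1$. By Zariski's main theorem $\Spec P'$ is open in $\Spec S$. So $\Spec P'/\pi$ is open and closed in $\Spec S/\pi$, and
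\[
S\otimes_PP^h=P^h\times S_2 .
\]
Choose $s\in S$ which vanishes outside $\Spec P'$ and equals $1$ in $P'/\pi$. It is a unit in $P^h$. Fix $c$ such that the functions $(\pi s)^cy_\nu$ on $|Z|$ are integral over $S$.

Let $N$ be large. Choose $r\in S$ with $r\equiv(s^{-c},0)$ modulo $\pi^N$, and put $\eta:=rs^c$. The coordinates of $\mu_\eta(Z)$ are integral over $P[1/\pi]$. So the push-forward of its generic fiber from $\Frac P'$ to $\Frac P$ defines a cycle $Z'\in\Ztr(\A^i)(P[1/\pi])$.

Over $P^h[1/\pi]$, the cycle $Z'$ is the sum of $\mu_\eta(Z)$ and a contribution from $S_2$. On the latter, the first coordinate $\eta y_1+1-\eta$ differs from $1$ by $\pi^{N-c}$ times an element integral over $P^h$. For $N>c$ it is a unit, so this contribution avoids the origin. Thus $\mu_\eta(Z)=Z'$ in $\cT(\Delta^{n,h}_m)$, and $\mu_\eta(Z)$ is zero in the quotient.

\medskip
\emph{Step 2: the homotopy.}
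The characteristic polynomial $\chi\in P[T]$ of $\eta$ is congruent to $(T-1)T^\delta$ modulo $\pi^N$. Let $u$ be the coordinate of $\Delta^1$ and set
\[
\chi_u:=(1-u)(T-1)T^\delta+u\chi .
\]
For $N>m$, it has coefficients in $P^z_m(\Delta^n\times\Delta^1)$ and is congruent to $(T-1)T^\delta$ modulo $\pi^{N-m}$. Over $P^h_m(\Delta^n\times\Delta^1)$, Hensel's lemma gives
\[
\chi_u=(T-\eta_u)\psi_u,\qquad\eta_u\equiv1,\quad\psi_u\equiv T^\delta\pmod{\pi^{N-m}},
\]
with $\eta_0=1$ and $\eta_1=\eta$. We claim that for large $N$ the cycle $\mu_{\eta_u}(Z)$ is zero in the quotient over each face $\partial_j\Delta^n\times\Delta^1$.

On $|E_j|$ there is a relation $\sum g_\nu y_\nu=1$, where a fixed power of $\pi$ makes the $g_\nu$ integral over $P^h_m(\Delta^{n-1})$. For the new coordinates $y'=\mu_{\eta_u}(y)$ we get
\[
\sum g_\nu y'_\nu=\eta_u+(1-\eta_u)g_1 .
\]
This is a unit for large $N$. So $\mu_{\eta_u}(E_j)$ avoids the origin.

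Next, the cycle
\[
\mu_*(\{\chi_u=0\}\times W_j)=\mu_{\eta_u}(W_j)+\mu_*(\{\psi_u=0\}\times W_j)
\]
is defined over $(\Delta^{n-1}\times\Delta^1)^z_m$. On $\{\psi_u=0\}$ the function $T^\delta$ is divisible by $\pi^{N-m}$. On $|W_j|$ a fixed power of $\pi$ makes $y_1$ integral. So for large $N$, both $T^\delta$ and $(Ty_1)^\delta$ are $\pi$ times integral elements, and $Ty_1+1-T$ is a unit. The last summand therefore avoids the origin, which proves the claim.

The cycles $W_j,E_j$ and the integers $c,\delta$ do not depend on $N$, so one $N$ meets all the requirements. Restricting $\mu_{\eta_u}(Z)$ to the simplices of the prism gives a null-homotopy of $Z$ in the quotient, relative to the boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:algebraization}]
Put $\cP':=\Ztr(\PP^i)/\Ztr(\PP^i\setminus0)$. The map $M\to C_*\cP'$ is a quasi-isomorphism on sections, by homotopy invariance.

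The injection $\cT\to\cP'$ is an isomorphism on henselian local schemes. By \cite[Theorem 13.12]{MVW}, the homology presheaves of $C_*(\cP'/\cT)$ vanish on fields. They are homotopy invariant and have transfers. So by Lemma \ref{Lem:local} and \eqref{Eq:interleave}, the map
\[
\{C_*\cT(\Delta^{\bullet,?}_m)\}_m\to\{C_*\cP'(\Delta^{\bullet,?}_m)\}_m
\]
is a pro-quasi-isomorphism for $?=z,h$. Now apply Lemma \ref{Lem:homotopy} and Proposition \ref{Prop:branches}.
\end{proof}

\section{Proof of the comparison theorems}\label{Sec:main}

\subsection{Polydiscs as resolutions}

\begin{lemma}\label{Lem:resolution}
Let $B_0$ be $\Z$ or $\OO$. Let $\Phi$ be a functor from $B_0$-algebras to the derived $\infty$-category of abelian groups which is left Kan extended from smooth $B_0$-algebras. For $?=h,c$, the augmentation induces a quasi-isomorphism
\[
\Phi(Q^?_m(\Delta^\bullet))\simeq\Phi(R/\pi^m).
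\]
\end{lemma}

\begin{proof}
Put $Q_n=Q^?_m(\Delta^n)$ and $x_j=\pi^mt_j$, so that $\sum x_j=\pi^m$. Any $n$ of the $x_j$ are polynomial coordinates on $R[\Delta^n]_m$, and modulo these the remaining one equals $\pi^m$. So $x_0,\dots,x_n$ is a regular sequence in $Q_n$ in any order, with quotient $R/\pi^m$. Consequently
\[
Q_n\to\prod_jQ_n/(x_j)\to\prod_{j<l}Q_n/(x_j,x_l)
\]
is exact in the middle. This says that $Q_n$ surjects onto the $n$-th matching ring of the augmented simplicial ring $Q_\bullet\to R/\pi^m$. The kernel lies in $IQ_n$, so it is a henselian ideal.

Smooth algebras have the lifting property for henselian surjections \cite{El}. Hence
\[
\Hom(S,Q_\bullet)\to\Hom(S,R/\pi^m)
\]
is a trivial Kan fibration for every smooth $B_0$-algebra $S$. The functor $\Phi$ is a colimit of functors $\Hom(S,-)\otimes C$ with $C$ constant, so the lemma follows.
\end{proof}

\begin{proposition}\label{Prop:complete}
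For $R$ smooth over $\OO$, the map $\{M(\Delta^{\bullet,h}_m)\}_m\to\{M(\Delta^{\bullet,c}_m)\}_m$ is a pro-quasi-isomorphism.
\end{proposition}

\begin{proof}
Let $\Phi$ be the left Kan extension of $S\mapsto M(S[1/\pi])$ from smooth $\OO$-algebras. The rings $Q^h_m(\Delta^n)$ and $Q^c_m(\Delta^n)$ are ind-smooth over $\OO$; for the second this uses excellence and Popescu's theorem. So $\Phi$ agrees with $M(-[1/\pi])$ on them. By Lemma \ref{Lem:resolution}, the map
\[
M(Q^h_m(\Delta^\bullet)[1/\pi])\to M(Q^c_m(\Delta^\bullet)[1/\pi])
\]
is a quasi-isomorphism, both sides being $\Phi(R/\pi^m)$. Now use \eqref{Eq:interleave}.
\end{proof}

\begin{proposition}\label{Prop:augmentation}
For $R$ as in \S\ref{Sec:Noether}, the augmentation
\[
\{\Z(i)(P^h_m(\Delta^\bullet))\}_m\to\{\Z(i)(R/\pi^m)\}_m
\]
is a pro-quasi-isomorphism.
\end{proposition}

\begin{proof}
By \eqref{Eq:interleave} we may replace $P$ by $Q$. The rings $Q^h_m(\Delta^n)$ and $R/\pi^m$ are local. Their motivic complexes lie in degrees $\le i$, by (M2) and (M4). So on these rings $\Z(i)$ agrees with $\Z(i)^{\mathrm{lisse}}$ by (M3), and Lemma \ref{Lem:resolution} applies.
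\end{proof}

\subsection{Proof of Theorems \ref{Th:modulus} and \ref{Th:gaga}}

Let $\Spec R$ run through the affine \'etale $X$-schemes. All our constructions are natural in $R$, so they define complexes on $X_\Nis$. For $?=z,h$ they commute with passage to the henselian local rings. All complexes formed with polydiscs have zero stalks on the generic fiber.

By Theorems \ref{Th:extension} and \ref{Th:moving} and Lemma \ref{Lem:cube-simplex}, we have pro-quasi-isomorphisms
\begin{align*}
\{z^i(R[1/\pi],\bullet)/N_m(R)\}_m&\simeq\{M(\Delta^{\bullet,z}_m)\}_m,\\
\{z^i_\an(\widehat R[1/\pi],\bullet;m)\}_m&\simeq\{M(\Delta^{\bullet,c}_m)\}_m .
\end{align*}
They are compatible with restriction, and with $z^i(R[1/\pi],\bullet)\simeq M(R[1/\pi])$. By Theorem \ref{Th:algebraization} and Proposition \ref{Prop:complete}, both right-hand sides are pro-quasi-isomorphic to $\{M(\Delta^{\bullet,h}_m)\}_m$ on $X_\Nis$. With Lemma \ref{Lem:modulus}, this proves the first assertion of Theorem \ref{Th:gaga}.

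It also identifies $\{z^i(-|\pi^m,\bullet)[-2i]\}_m$ with the fiber of the bottom row of the square
\[
\begin{array}{ccc}
\Z(i)(R)&\longrightarrow&\Z(i)(P^h_m(\Delta^\bullet))\\
\downarrow&&\downarrow\\
\Z(i)(R[1/\pi])&\longrightarrow&\Z(i)(\Delta^{\bullet,h}_m).
\end{array}
\]
This square is cartesian. Indeed, in simplicial degree $n$ the right vertical fiber is the cohomology of $P^h_m(\Delta^n)$ with supports in $\{\pi=0\}$. By Nisnevich excision it equals that of the polynomial ring $R[\Delta^n]_m$. By $\A^1$-invariance it equals that of $R$.

By Proposition \ref{Prop:augmentation}, the top right corner may be replaced by $\{\Z(i)(R/\pi^m)\}_m$. The horizontal fibers now give the comparison in Theorem \ref{Th:modulus}. The vertical fibers, together with (M2), give the triangle in Theorem \ref{Th:gaga}.

The spectral sequence of Theorem \ref{Th:modulus} is that of the motivic filtration on $K(X,X_m)$. By (M1), only finitely many weights contribute in each degree, uniformly in $m$. \qed

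\subsection{Proof of Corollary \ref{Cor:local}}

Since $\OO$ is henselian, Nisnevich hypercohomology of $\Spec\OO$ is computed by sections. The tower defining $\widehat z^{\,i}(F,\bullet)$ has surjective transition maps, so its limit is its derived limit. The first assertion now follows from Theorem \ref{Th:gaga}.

Let $k$ be finite and $i\ge2$. Then $\Z(i)(k)$ and $\Z(i-1)(k)$ have finite total cohomology. By (M4) and the triangle of Theorem \ref{Th:gaga}, the complex $C:=\Z(i)_\an(\Spec\OO)$ satisfies $C\simeq\Rlim_N C/N$.

We claim that $\Z(i)(F)\to C$ is a quasi-isomorphism modulo every prime $\ell$. By the cartesian square above, it suffices to check this for
\[
\Z(i)(\OO)\to\Rlim_m\Z(i)(\OO/\pi^m).
\]
On these local rings, $\Z/\ell(i)$ is the truncation $\tau^{\le i}$ of \'etale cohomology if $\ell\ne p$, and of syntomic cohomology if $\ell=p$ \cite[Theorem D]{Bo1}. For $\ell\ne p$ the claim is then clear.

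For $\ell=p$, syntomic cohomology commutes with this limit. Indeed, it is the equalizer of two maps between completely filtered complexes, whose graded pieces are finitely filtered by shifts of $p$-completed exterior powers of the cotangent complex \cite{BMS}, \cite[\S5]{AMMN}. These commute with the limit because $\{L_{(\OO/\pi^m)/\OO}\}_m$ is pro-zero. The truncation $\tau^{>i}$ is the same for $\OO$ and all its quotients $\OO/\pi^m$, by \cite[Theorem 5.2]{AMMN}. So $\tau^{\le i}$ also commutes with the limit, which proves the claim.

Finally, $F$ has cohomological dimension $2\le i$. The norm residue theorem therefore gives $\Z/N(i)(F)\simeq R\Gamma(F,\mu_N^{\otimes i})$. Taking the limit over $N$ yields $C\simeq R\Gamma(F,\widehat\Z(i))$. \qed

\section{Remarks on the hypotheses}\label{Sec:remarks}

Theorems \ref{Th:modulus} and \ref{Th:gaga} concern the system of all multiples of the special fiber. They make no assertion about a single modulus, or about moduli with horizontal components.

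The arguments of \S\S\ref{Sec:moving}--\ref{Sec:translation} only need the generic fiber to be smooth. Smoothness over $\OO$ is used in \S\S\ref{Sec:Noether}--\ref{Sec:main}, and we do not prove the comparison for bad reduction.

The groups $\CH^i_\an(A,n)$ depend only on $A$. The complex $\Z(i)_\an(X)$, on the other hand, is defined with the Nisnevich topology of the model $X$. We have not compared it with hypercohomology on the rigid generic fiber.

\end{document}
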